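\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\def\M{{\mathcal M}}
\def\oM{{\overline{\mathcal M}}}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\K{{\mathbb K}}
\def\B{{\mathcal B}}
\def\cC{{\mathcal C}}
\def\cH{{\mathcal H}}
\def\cS{{\mathcal S}}
\def\fI{{\mathfrak I}}
\def\fb{{\mathfrak b}}
\def\fh{{\mathfrak h}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\val}{val}

\begin{document}

\title{Tautological groups of $\M_{g,n}$ below the middle degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every $\varepsilon>0$, all sufficiently large $g$ and all $n$, we determine the tautological groups of $\M_{g,n}$ in degrees $d\le(\frac12-\varepsilon)g$: the Faber--Zagier relations, in Pixton's form with marked points, are a basis of the relations. For $d<2g/5$ and every $g\ge2$ we also prove the perfect pairing property proposed by Buryak, Shadrin and Zvonkine.
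\end{abstract}

\section{Introduction}

This paper is about the relations between $\psi$- and $\kappa$-classes on the moduli space $\M_{g,n}$ of smooth pointed curves. These classes generate the tautological ring $R^*(\M_{g,n})\subset H^{\rm even}(\M_{g,n};\Q)$.

The ring is understood at its two ends. It vanishes above degree $g-1$ (\cite{Loo,Ion}). Buryak, Shadrin and Zvonkine \cite{BSZ} proved that $R^{g-1}(\M_{g,n})=\Q^n$ and found all relations in this degree. A second proof, with upper bounds in lower degrees, is given in \cite{KLLS}. At the other end, Harer stability shows that there are no relations on $\M_g$ in degrees up to $g/3$.

In between we have the Faber--Zagier relations, which were conjectured to be complete in \cite{PP,Pix12}. For $n=0$ computer calculations confirm this for $g\le23$ and $g=25$ (see \cite{Fab,Pix26}). With marked points the rings are known for $g\le4$ (\cite{Cam}). A counterexample to the completeness of Pixton's full system of relations, with very large $g$ and $n$, is announced in \cite{OAI}. We prove completeness on $\M_{g,n}$ in a range that is asymptotically the whole lower half of the ring.

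The idea is as follows. We write the intersection numbers of \cite{BSZ} as residues. A relation then gives a linear form on the $1$-forms in certain variables $a_0,a_1,a_2,\ldots$, subject to a system of quadratic equations. Once $a_2$ is inverted, it is easy to bound the dimension of the space of solutions by the number of Faber--Zagier relations. For $d<2g/5$ inverting $a_2$ changes nothing. Most of the work goes into showing that it is still allowed up to $(\frac12-\varepsilon)g$. For this we construct homology classes by gluing surfaces.

\subsection{Tautological ring}

We assume $g\ge2$. As in \cite{BSZ}, $\kappa_{k_1,\ldots,k_m}$ is the push-forward of $\prod_j\psi_{n+j}^{k_j+1}$ from $\oM_{g,n+m}$ to $\oM_{g,n}$. Let $S^d$ be the degree $d$ part of the polynomial ring $\Q[\psi_1,\ldots,\psi_n,\kappa_1,\kappa_2,\ldots]$. A \emph{relation} is an element of the kernel of $S^d\to R^d(\M_{g,n})$. For power series $\Psi=\sum\Psi_kt^k$ and $\Phi_s=\sum\Phi_{s,k}t^k$ put
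\begin{align}
\Omega(\Psi;\Phi_1,\ldots,\Phi_n)&:=\Psi_0^{2-2g-n}\exp\Big(-\sum_{k\ge1}\kappa_k[t^k]\log\Psi\Big)\prod_{s=1}^n\Phi_s(\psi_s)\notag\\
&=\sum_{m\ge0}\frac{(-1)^m}{m!}\sum_{k_1,\ldots,k_m\ge1}\frac{\Psi_{k_1}\cdots\Psi_{k_m}}{\Psi_0^{2g-2+n+m}}\,\kappa_{k_1,\ldots,k_m}\prod_{s=1}^n\Phi_s(\psi_s).\label{Omega}
\end{align}
Throughout the paper
$$
\delta:=3d-g-1,\qquad L:=g-1-2d.
$$

\subsection{Faber--Zagier relations}

Let
$$
A=\sum_{j\ge0}\frac{(6j)!}{(3j)!(2j)!}t^j,\qquad B=\sum_{j\ge0}\frac{6j+1}{6j-1}\frac{(6j)!}{(3j)!(2j)!}t^j,\qquad C_{3k}=t^kA,\qquad C_{3k+1}=t^kB.
$$
Substitute in $\Omega$ the series
\begin{equation}\label{family}
\Psi=A+\sum_{m\ge1}p_mC_m,\qquad \Phi_s=\sum_{m\ge0}p_{s,m}C_m,
\end{equation}
where $m\not\equiv2\pmod3$. The degree $d$ part of the coefficient of $\prod_ip_{\sigma_i}\prod_sp_{s,e_s}$ is a relation whenever
\begin{equation}\label{range}
\delta-\sum\sigma_i-\sum e_s\quad\text{is even and non-negative}.
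\end{equation}
These are the restrictions to $\M_{g,n}$ of the relations of \cite{Pix12}, proved in \cite{PPZ1}; the case $n=0$ is due to \cite{PP}. We call them the \emph{Faber--Zagier relations}. Their number $D_n(\delta)$ is given by
$$
\sum_\delta D_n(\delta)x^\delta=\frac1{1-x^2}\left(\frac{1+x}{1-x^3}\right)^n\prod_{m\ge1,\ m\not\equiv2\,(3)}\frac1{1-x^m}.
$$

\subsection{Main results}

\begin{thm}\label{main}
For every $\varepsilon>0$ there is $g_0$ with the following property. If $g\ge g_0$, $n\ge0$ and $d\le(\frac12-\varepsilon)g$, then the Faber--Zagier relations form a basis of the space of relations in $S^d$. In particular,
$$
\dim R^d(\M_{g,n})=\dim S^d-D_n(3d-g-1).
$$
\end{thm}

The second result concerns the generalized perfect pairing property, which was stated and left open in \cite{BSZ}. Two degrees are called complementary if their sum is $g-1$, or $g-2$ when $n=0$.

\begin{thm}\label{pairing}
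Let $g\ge2$, $n\ge0$ and $d<2g/5$. A class in $R^d(\M_{g,n})$ is zero if its products with all tautological classes of complementary degree are zero. The conclusion of Theorem~\ref{main} also holds in this range.
\end{thm}

The Faber--Zagier relations hold in the Chow ring (\cite{Jan1}), so both theorems hold there too. Some bound on $d$ is necessary in Theorem~\ref{pairing}, since the pairing has a kernel on $R^{12}(\M_{25})$ (\cite{Pix26}).

Faber \cite{Fab} observed in examples that for $n=0$ and $2d\le g-2$ the number of relations depends only on $\delta$, and Faber and Zagier guessed the value $D_0(\delta)$ (see \cite{Ber}). Theorem~\ref{main} proves this for $d\le(\frac12-o(1))g$. We do not reach the exact bound $2d\le g-2$, and our proof gives no explicit value of $g_0$.

\subsection{Organization of the paper}

In Section~\ref{sec:pairing} we introduce the residues and prove Theorem~\ref{pairing}. In Section~\ref{sec:three} we state Propositions~\ref{P1}, \ref{P2} and~\ref{P3} and deduce Theorem~\ref{main} from them. Section~\ref{sec:boundary} constructs the homology classes needed for Proposition~\ref{P1}. Section~\ref{sec:lemmas} contains two technical lemmas, and Section~\ref{sec:proofs} proves the other two propositions.

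\section{Generalized perfect pairing}\label{sec:pairing}

\subsection{Top intersections as residues}

Let $\K=\Q[\Psi_0^{\pm1},\Psi_k,\Phi_{s,k}]$. Give $\Psi_k$ and $\Phi_{s,k}$ \emph{degree} $k$ and \emph{genus} $-\frac12$. Let $\K_{d,h}$ be the part of degree $d$ and genus $h$ that is linear in each $\Phi_s$. By \eqref{Omega}, the class $\Omega$ identifies $S^d$ with the dual of $\K_{d,g-1}$. We regard $P\in S^d$ as a linear form on $\K$ that is zero on the other homogeneous components. A Faber--Zagier relation is then the form that makes the substitution \eqref{family} and takes a coefficient.

By \cite[Section 2]{BSZ}, the classes $\mu_s=\lambda_g\lambda_{g-1}\prod_{i\ne s}\psi_i$ vanish on the boundary of $\oM_{g,n}$, and for $\sum d_i+\sum k_j=g-1$ we have
$$
\int_{\oM_{g,n}}\mu_s\,\kappa_{k_1,\ldots,k_m}\prod\psi_i^{d_i}=c_g\frac{(2d_s+1)(2g-3+n+m)!}{\prod(2d_i+1)!!\prod(2k_j+1)!!},\qquad c_g\ne0.
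$$
For $n=0$ the same formula holds in degree $g-2$, with $\lambda_g\lambda_{g-1}$ in place of $\mu_s$ and without the factor $2d_s+1$. This is Faber's intersection number formula (see \cite{BS}).

Let $\partial^{-1}$ be termwise integration in a variable $X$, and put
$$
w=\Psi(\partial^{-1})X^{1/2}=\sum_j\frac{2^j\Psi_j}{(2j+1)!!}X^{j+1/2},\qquad \phi_s=\Phi_s(\partial^{-1})X^{1/2}.
$$
We write $\Res$ for the residue at $X=0$, and $\doteq$ for equality up to a non-zero constant. The binomial theorem gives
\begin{equation}\label{socle}
\int_{\oM_{g,n}}\mu_s\Omega\doteq\Res w^{2-2g-n}\prod_{i\ne s}\phi_i\,d\phi_s,\qquad
\int_{\oM_g}\lambda_g\lambda_{g-1}\Omega\doteq\Res w^{2-2g}dX.
\end{equation}
The first constant does not depend on $s$.

\subsection{New variables}

Let $I(a,t)=a^{-1/2}(1+\frac34t/a^2+\cdots)$ be the solution in $a^{-1/2}\Q[[t/a^2]]$ of
\begin{equation}\label{ODE}
4tI_{aa}+2aI_a+I=0.
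\end{equation}
Put $v=I(a,\partial^{-1})w$ and $u_s=I(a,\partial^{-1})\phi_s$. Each of these series in $a$ and $X$ solves
\begin{equation}\label{PDE}
\partial_a(4u_a+2au_X)=u_X.
\end{equation}
Define $y=X^{1/2}a^{-1/2}+\cdots$ by $a=y^2+X/y^2$. Then
\begin{equation}\label{yder}
y_a=\frac{y^3}{2(y^4-X)},\qquad y_X=-\frac{y}{2(y^4-X)},\qquad 4y_a+2ay_X=\frac1y.
\end{equation}
So $y$ solves \eqref{PDE}, and therefore $y=I(a,\partial^{-1})X^{1/2}$. Since $X-ay^2+y^4=0$, the $j$-fold integral of $y$ in $X$ is $\frac1{j!}\int_0^y(X-ax^2+x^4)^jdx$. Hence
\begin{equation}\label{vformula}
v=\sum_j\frac{\Psi_j}{j!}\int_0^y(X-ax^2+x^4)^jdx=y\sum_j\frac{\Psi_j}{j!}\int_0^1(1-\tau^2)^j(X-y^4\tau^2)^jd\tau,
\end{equation}
and similarly for $u_s$. Solving for $y$ in terms of $v$, we obtain expansions
$$
a=\sum_{m\ge0}a_mv^{4m-2},\qquad u_s=\sum_{m\ge0}u_{s,m}v^{4m+1},\qquad a_m,u_{s,m}\in\K[[X]],\qquad a_0=w^2.
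$$
Put $f_k=a_{k+1}|_{X=0}$ and $\gamma_{s,m}=u_{s,m}|_{X=0}$. At $X=0$ formula \eqref{vformula} reads
\begin{equation}\label{vzero}
v=\sum_j(-2)^j\frac{(2j-1)!!}{(4j+1)!!}\Psi_ja^{2j+1/2}.
\end{equation}
Thus $f_0=\Psi_0^{-2}$, the change of variables is triangular, and $\K_{d,g-1}$ has a basis of monomials in $f_0^{\pm1},f_1,f_2,\ldots$ and the $\gamma_{s,m}$.

Now take $v$ and $X$ as independent variables, with derivatives denoted by a prime and a dot. Let $b=\sum\dot a_mv^{4m-1}/(4m-1)$. We have $u_a=u'/a'$ and $u_X=\dot u-u'\dot a/a'$. Equation \eqref{PDE}, first for $u=v$ and then for general $u$, becomes
\begin{equation}\label{system}
2ab'-a'b=4,\qquad 2a\dot u'+a'\dot u=bu''.
\end{equation}
Comparing coefficients gives $\vartheta_0=dX$, $\vartheta_e=0$ for $e\ge1$, and $\vartheta_{s,e}=0$ for $e\ge0$, where
$$
\vartheta_e=\sum_{m+j=e+1}\frac{2j-m}{4j-1}a_m\,da_j,\qquad
\vartheta_{s,e}=\sum_{m+j=e+1}\Big((2j+m)a_m\,du_{s,j}-\frac{j(4j+1)}{4m-1}u_{s,j}\,da_m\Big).
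$$

\subsection{Currents}

Let $\B$ be the polynomial ring on the symbols $a_m,u_{s,m}$. It maps to $\K[[X]]$. Give $X$ degree $-1$ and genus $0$. Then $a_m$ has degree $m-1$ and genus $2m-1$, and $u_{s,m}$ has degree $m$ and genus $2m$.

\begin{lemma}\label{kernel}
Suppose that the products of $P\in S^d$ with all classes of complementary degree vanish. Then $P(\Res\eta)=0$ for every $1$-form $\eta$ over $\B[a_0^{-1}]$.
\end{lemma}
\begin{proof}
By the definition of $v$ and $u_s$, the elements of $\B[a_0^{-1}]$ are polynomials in $w^{\pm1}$, $\partial^{-k}w$ and $\partial^{-k}\phi_s$. So we may take $\eta=G\,dX$, $G\,d\phi_s$ or $G\,dw$, with $G$ a monomial in these series. Only the case of total homogeneity $2-2g<0$ matters. In that case integration by parts reduces $G\,dw$ to the other two types.

We have $\Omega(H\Psi;H_s\Phi_s)=\Omega(H;H_s)\,\Omega(\Psi;\Phi_s)$ for any series $H,H_s$. Hence $P$ kills the residues \eqref{socle} with $w,\phi_s$ replaced by $H(\partial^{-1})w$, $H_s(\partial^{-1})\phi_s$. Expanding in the coefficients of $H$ and $H_s$ produces all forms of the first two types.
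\end{proof}

Define the \emph{height} of $a_m$ to be $\max(m-2,0)$ and that of $u_{s,m}$ to be $m$. The height is additive on monomials, and a differential has the height of its variable. A \emph{monomial form} is a form
$$
a_0^{-i}a_1^ja_2^l\,F\,d\zeta\qquad(i,j,l\in\Z)
$$
of degree $d$ and genus $g-1$, linear in each $u_s$. Here $\zeta$ is a variable of $\B$, and $F$ is a monomial in $a_3,a_4,\ldots$ and the $u_{s,m}$. We call $i$ the \emph{pole order}, and write $\#F$ for the number of factors $a_m$ in $F$. If the form has height $h$, then the conditions on the degree and the genus say that
\begin{equation}\label{exponents}
j=h-\delta-2+2i-o,\qquad l=L+i-j-\#F-o'.
\end{equation}
Here $o=2$ for $\zeta=a_0$, $o=1$ for $\zeta=a_1$, and $o=0$ otherwise. Also $o'=1$ if $\zeta$ is one of the $a_m$, and $o'=0$ otherwise.

A \emph{current} is a linear form on the span of the monomial forms that vanishes on exact forms, on multiples of $\vartheta_e$ ($e\ge1$) and $\vartheta_{s,e}$ ($e\ge0$), and on monomial forms with $i\le0$. We extend it by zero to the other homogeneous components. A current is \emph{admissible} if it also vanishes on monomial forms with $j\ge0$.

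\subsection{The upper bound}\label{sec:bound}

Let $\widehat\B$ be the completion of $\B[a_2^{-1}]$ at the ideal $(a_0,a_1)$. Modulo this ideal, $\vartheta_e$ has leading term $\frac{2e-4}{4e-5}a_2\,da_{e-1}$ and $\vartheta_{s,e}$ has leading term $2e\,a_2\,du_{s,e-1}$. So the forms
$$
da_1,\qquad \vartheta_e\ \ (e\ge1,\ e\ne2),\qquad \vartheta_{s,e}\ \ (e\ge1)
$$
are a basis of the $1$-forms modulo every power of $(a_0,a_1)$. Let $\xi$ be the continuous derivation of $\widehat\B$ with $\xi a_1=1$ on which the other basis forms vanish. It is homogeneous. Put $\theta=\vartheta_0(\xi)=\frac23a_0+a_1\xi a_0$.

Expand the powers of $a=a_2v^6(1+\cdots)$ binomially, and define the residues in $v$
$$
r_k=\res a^{1/2-2k}dv,\qquad r_{s,k}=\res a^{1/2-2k}du_s.
$$
They lie in $a_2^{1/2}\widehat\B$. We ignore the invertible factor $a_2^{1/2}$ when forming ideals.

\begin{lemma}\label{derivative}
The element $\vartheta_2(\xi)$ is a unit times $\theta r_1$. For $c=\frac12-2k$ we have
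\begin{align*}
(2c-1)\,\xi r_k&\equiv4c(c-1)\theta\,r_{k+1}&&\bmod\ \vartheta_2(\xi),\\
(2c-1)\,\xi r_{s,k}&\equiv4c(c-1)\theta\,r_{s,k+1}&&\bmod\ \vartheta_2(\xi),\ \vartheta_{s,0}(\xi).
\end{align*}
\end{lemma}
\begin{proof}
Let a dot stand for $\xi$. Then $2ab'-a'b=4\theta+4\vartheta_2(\xi)v^8$. After multiplication by $a^{-3/2}$ the left side is a derivative in $v$. Taking residues gives the first statement, since $\res v^8a^{-3/2}dv$ is a unit.

Modulo the indicated elements, \eqref{system} holds with $4$ replaced by $4\theta$. Multiply its second equation by $a^{c-1}$, integrate by parts, and use $a'b=2ab'-4\theta$. This gives
$$
\frac{2c-1}c\res a^c\dot u'\,dv=-(2c-1)\res a^{c-1}b'u'\,dv+4(c-1)\theta\res a^{c-2}u'\,dv.
$$
As $b'=\dot a$, these are the required congruences for $u=v$ and $u=u_s$.
\end{proof}

\begin{proposition}\label{bound}
The space of admissible currents has dimension at most $D_n(\delta)$.
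\end{proposition}
\begin{proof}
Let $\cH$ be the quotient of $\B[(a_0a_1a_2)^{-1}]$ by the span of the monomials in which $a_0$ or $a_1$ has a non-negative exponent. Both $\widehat\B$ and $\xi$ act on $\cH$. An admissible current has the form $\eta\mapsto\Lambda_1(\eta(\xi))$, where $\Lambda_1$ is a linear form on $\cH$ that kills $\xi\cH$.

The ideal $\mathfrak a=\{G\in\widehat\B:\Lambda_1(G\cH)=0\}$ is stable under $\xi$ and contains $\vartheta_2(\xi)$ and $\vartheta_{s,0}(\xi)$. Since $\theta\equiv\frac23a_0$ modulo $a_1$, induction on the order of the pole in $a_1$ shows that $\theta\cH=\cH$. Thus $\theta G\in\mathfrak a$ implies $G\in\mathfrak a$. The left sides in Lemma~\ref{derivative} vanish for $k=0$. By induction, $r_k$ and $r_{s,k}$ lie in $\mathfrak a$ for all $k\ge1$.

Because $\xi a_1=1$, every element of $\cH$ is congruent modulo $\xi\cH$ to one with a simple pole in $a_1$. Modulo $(a_0,a_1)$, the equation $r_k=0$ expresses $a_{3k+1}$ through lower $a_m$, and $r_{s,k}=0$ expresses $u_{s,3k-1}$ through lower $u_{s,m}$. By induction on the order of the pole in $a_0$, the form $\Lambda_1$ is determined by its values on
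$$
a_0^{-i-1}a_1^{-1}a_2^l\prod a_{\sigma_j+2}\prod u_{s,e_s},\qquad i\ge0,\quad \sigma_j,e_s\not\equiv2\pmod 3.
$$
By \eqref{exponents} we have $2i+\sum\sigma_j+\sum e_s=\delta$, and $l$ is determined. These monomials are counted by $D_n(\delta)$.
\end{proof}

\subsection{Faber--Zagier relations in the new variables}

We carry heights over to $X=0$. Thus $f_k$ has height $k-1$ for $k\ge1$, and $\gamma_{s,m}$ has height $m$.

\begin{lemma}\label{FZ}
The Faber--Zagier relations extend to linear forms on $\K[f_1^{-1}]$. The extensions kill all monomials of height greater than $\delta$ and all multiples of $r_k|_{X=0}$, $k\ge1$. They are linearly independent.
\end{lemma}
\begin{proof}
Put $a=x^2+16x^6$. By Lagrange inversion, the series \eqref{vzero} equals $x$ for $\Psi=A$ and $-x-\frac{96}5x^5$ for $\Psi=B$. Multiplication of $\Psi$ by $t$ acts on \eqref{vzero} as the operator $-\frac14\partial_a^{-2}(2a\partial_a+1)$. This operator preserves $x\Q[x^4]$ and raises the degree by exactly $12$. So under \eqref{family} we have
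$$
v=x+\sum p_mv_m(x),\qquad u_s=\sum p_{s,m}v_m(x),\qquad v_m\in x\Q[x^4],\quad\deg v_m=4m+1.
$$
The series $f_1$ has constant term $16$, so the substitution extends to $\K[f_1^{-1}]$.

Give $p_m$ and $p_{s,m}$ weight $m$, and give $x$ weight $-\frac14$. Eliminating $x$ shows that $f_{m+1}$ and $\gamma_{s,m}$ have only terms of weight at least $m$. For $m\not\equiv2\pmod3$, the terms of weight $m$ are a non-zero multiple of $p_m$, respectively $p_{s,m}$, plus products of several variables. This triangularity gives the statements on heights and on independence.

Computed in the variable $x$, the residue $r_k$ is a multiple of the coefficient of $a^{2k-1/2}$ in the expansion of $v$ at $x=\infty$. For $k\ge1$ these coefficients vanish for $x$ and $x^5$, for degree reasons. Our operator preserves this property, because $2a\partial_a+1$ kills $a^{-1/2}$. Hence $r_k=0$ under \eqref{family}.
\end{proof}

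\subsection{Proof of Theorem~\ref{pairing}}

The inequality $d<2g/5$ means that $L\ge\delta+1$. Let $P$ be as in Lemma~\ref{kernel}. The form $P\circ\Res$ is defined on the $1$-forms over $\B[(a_0a_1)^{-1}]$, and there it satisfies all the conditions for an admissible current. It determines $P$, because $\Res G\,da_0/a_0=G|_{X=0}$ for $G\in\B[a_1^{-1}]$.

Extend it by zero to the monomial forms with $l<0$. To see that the extension is admissible, consider a product of $a_0^{-i}a_1^{-j}a_2^lF$, where $i,j\ge1$, with one of $1$, $d\zeta$, $\vartheta_e$ ($e\ge1$), $\vartheta_{s,e}$. If it has degree $d$ and genus $g-1$, then the computation behind \eqref{exponents} gives $\#F\le\hgt F\le\delta+1$ and $l\ge L-\#F\ge0$. So inverting $a_2$ imposes no new condition. By Proposition~\ref{bound}, the space of such $P$ has dimension at most $D_n(\delta)$.

This space contains all relations. A monomial of degree $d$ and height at most $\delta$ in $\K[f_1^{-1}]$ contains $f_1$ with exponent at least $d-2\delta\ge0$. By Lemma~\ref{FZ}, the $D_n(\delta)$ Faber--Zagier relations are therefore independent in $S^d$. So they form a basis of this space, which proves the theorem.\qed

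\section{Completeness: three statements}\label{sec:three}

\subsection{Three statements}

Recall that $a_0=w^2$ is a series in $X$. With $a=\sum f_mv^{4m+2}$, define
$$
\omega_k=\res v^{-4k-2}\,a_0|_{X=-a^2/4}\;da\ \in\K.
$$
This element has degree $k-1$ and genus $2k$.

\begin{proposition}\label{P1}
Let $G\in\K_{d,g}$ be a monomial in $f_k$ $(k\ge0)$, $\omega_k$ $(k\ge1)$ and $\gamma_{s,m}$ $(m\ge0)$. Then every relation $P\in S^d$ vanishes on $G/f_0$.
\end{proposition}

The exponent of $f_0$ in a monomial is determined by the genus. So in the rest of this section we put $\Psi_0=f_0=1$, and regard $P$ as a linear form on $\cS=\Q[f_1,f_2,\ldots,\gamma_{s,m}]$.

\begin{proposition}\label{P2}
Let $K\ge2$ and $Q=\Q[f_1,f_2,\ldots]/(f_k,\omega_k:k\ge K)$. Then $f_2,f_3,\ldots$ are nilpotent in $Q$, and $r_k|_{X=0}$ vanishes in $Q[f_1^{-1}]$ for all $k\ge1$.
\end{proposition}

Let $\fI_K\subset\B[a_2^{-1}]$ be the ideal generated by the monomials in $a_3,a_4,\ldots$ of height at least $K$ and by the $r_k$, $k\ge1$. This makes sense because $r_k$ is homogeneous, and so has only finitely many terms of each height.

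Given $M\ge3$, call $a_3,\ldots,a_M$ \emph{small}, and call the $a_m$ with $m>M$ and all $u_{s,m}$ \emph{large}. Let $\fb_h\subset\B[a_2^{-1}]$ be the ideal generated by the monomials of height at least $h$ in the large variables.

\begin{proposition}\label{P3}
For every $M\ge3$ there is $N\ge1$ such that
$$
a_i^Na_j^{MN}\in\fb_{(M-2)(j-2)N}+\fI_K\qquad\text{for $i=0,1$, for $3\le j\le M$ and for all $K$.}
$$
\end{proposition}

\subsection{Extension of a relation}

Fix $\varepsilon$ and an integer $M\ge\max(3,100/\varepsilon)$. Take $N$ from Proposition~\ref{P3} and put $K=M^3N$. The ideal $\mathfrak c=(f_k,\omega_k:k\ge K+3)$ is generated by these $f_k$ and by the $\omega_k$ with $K+3\le k\le K'$, for some $K'\ge K+3$. By Proposition~\ref{P2} there is $K''\ge K$ such that $\fI:=\fI_{K''}$ satisfies
$$
\mathfrak i:=\fI|_{X=0}\subset\mathfrak c\,\cS[f_1^{-1}].
$$
All these choices depend only on $\varepsilon$.

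Let $d\le(\frac12-\varepsilon)g$. By Theorem~\ref{pairing} we may assume that $\delta\ge0$. Put
$$
q=\lceil d/K\rceil,\qquad \nu=\lceil3d/M\rceil+(M+1)M^2N.
$$
We take $g$ so large that $L\ge20\nu$. Note that $d-\delta=L+2$.

Let $F$ be a monomial of height $h$ in the small and large variables. Split its small part into at most $h/(MN)$ blocks $a_j^{MN}$ and a remainder of height at most $M^3N$. Apply Proposition~\ref{P3} to each block and expand the product. Each block has height at most $M^2N$, so for $i=0,1$ we get
\begin{equation}\label{general}
a_i^{\lfloor h/M\rfloor}F\in\fb_{(1-2/M)h-(q+M)M^2N}+\fI^q.
\end{equation}
In particular,
\begin{equation}\label{compress}
a_0^\nu F,\ a_1^\nu F\in\fb_{h-\nu}+\fI^q\qquad\text{if }h\le d.
\end{equation}
Call $F$ \emph{short} if $h\le d$ and its small part has height at most $\nu$. In this case $\#F\le\nu+d/(M-1)\le2\nu$.

\begin{lemma}\label{extension}
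For $g$ large in terms of $\varepsilon$, every relation $P\in S^d$ extends to a linear form $\widetilde P$ on $\cS[f_1^{-1}]$ that kills $\mathfrak i^q$ and all monomials of height greater than $\delta+\nu$.
\end{lemma}
\begin{proof}
Consider the generators $f_k$ ($k\ge M$), $\gamma_{s,m}$ and $\omega_k$ ($K+3\le k\le K'$), and assign to $\omega_k$ the height $k-3$. The height of each generator is three times its degree minus its genus. It is also at least $1-2/M$ times its degree. Let $\fh_h\subset\cS$ be the ideal generated by the products of generators of total height at least $h$. Such a product, multiplied by any monomial of $\cS$, has genus at most $3d-h$ if it has degree $d$. So $P$ kills $\fh_{\delta+1}$ by Proposition~\ref{P1}.

The graded ring of the filtration $\fh$ is a polynomial ring in the $f_k$ ($k>K'$) and the $\gamma_{s,m}$ over $\operatorname{gr}\Q[f_1,\ldots,f_{K'}]$. The latter ring is generated by $f_1$, by $f_2,\ldots,f_{M-1}$, and by finitely many of our generators. The elements $f_2,\ldots,f_{M-1}$ are nilpotent in it, by Proposition~\ref{P2}. Its $f_1$-power torsion is a finitely generated ideal killed by a power of $f_1$. Hence this torsion is a finite module over the subalgebra generated by our generators.

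It follows that $\fh_h/\fh_{h+1}$ has no $f_1$-power torsion in degree $d$ when $h<(1-2/M)d-C$, where $C$ depends only on $\varepsilon$. For large $g$ this covers all $h\le\delta$. Then $\cS/\fh_{\delta+1}$ injects into its localization in degree $d$, and we can choose $\widetilde P$ that kills $\fh_{\delta+1}[f_1^{-1}]$. This ideal contains $\mathfrak i^q$, since $\mathfrak c\subset\fh_K$ and $qK>\delta$. By \eqref{general} with $i=1$, it also contains the monomials of height greater than $\delta+\nu$.
\end{proof}

We take $\widetilde P$ to be zero outside the homogeneous component of $P$, and put $\Lambda=\widetilde P\circ\Res$. This is a current. By Lemma~\ref{flow} below, every coefficient in $X$ of an element of $\fI$ lies in $\mathfrak i$. So $\Lambda$ kills all multiples of $\fI^q$. Moreover,
\begin{equation}\label{short}
\Lambda\text{ kills every monomial form with $0\le j\le10\nu$ and short $F$.}
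\end{equation}
Indeed, either $i\le0$, or \eqref{exponents} gives $l\ge L-12\nu\ge0$ and Lemma~\ref{kernel} applies.

\subsection{The current is admissible}

Let $V(i,h)$ be the statement that $\Lambda$ kills all monomial forms with $j\ge0$, pole order at most $i$ and height at least $h$. Put $E(i,h)=h-\delta-2+2i$.

\begin{lemma}\label{raise}
Let $h\le d$ and $2\le E(i,h)\le10\nu$. Suppose that $i\ge2$, or that $i=1$ and $h>\delta+\nu$. Then $V(i-1,h)$ implies $V(i,h)$.
\end{lemma}
\begin{proof}
Consider the monomial forms of pole order $i$ and height at least $h$. They all have $j\ge0$ by \eqref{exponents}. Since $j$ and $l$ are determined by $F\,d\zeta$, we denote the value of $\Lambda$ by $[F\,d\zeta]$.

First, $[F\,da_0]=0$. For $i=1$ this follows from Lemma~\ref{extension}. For $i\ge2$ it follows from $V(i-1,h)$ and the vanishing of $\Lambda$ on $d(a_0^{1-i}a_1^ja_2^lF)$.

Next take a multiple $a_0^{-i}a_1^ja_2^lF\vartheta_m$ whose terms all have height at least $h$. Its term with $da_0$ shows that $j\ge0$, so its term with $a_0\,da_{m+1}$ is killed by $V(i-1,h)$. We obtain
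\begin{equation}\label{recursion}
\frac{2m-1}{4m-1}[F\,da_m]+\frac{2m-4}{4m-5}[F\,da_{m-1}]+\sum_{k=3}^{m+1}c_{m,k}[a_kF\,da_{m+1-k}]=0,
\end{equation}
with rational $c_{m,k}$. If $\hgt F\ge h$, this holds for all $m\ge1$, and induction on $m$ gives $[F\,da_m]=0$. If $\hgt F<h$, it holds for $m\ge h+3-\hgt F$.

Suppose that some $[F\,da_m]$ is non-zero. Only finitely many $F$ occur. Among them choose one whose large part has maximal height and which, subject to this, has maximal height. Then the last sum in \eqref{recursion} vanishes. So $[F\,da_m]\ne0$ for all $m\ge h+2-\hgt F$.

We claim that $F$ is short. Otherwise its small part $F'$ satisfies $a_1^\nu F'\in\fb_1+\fI^q$, by \eqref{compress}. Take $m\ge h+2$ so large that $j\ge\nu$. Then $[F\,da_m]$ is a combination of values of $\Lambda$ on forms of height at least $h$ with $j\ge0$. Each of them has a smaller pole order, or a coefficient whose large part has greater height. All these values vanish, a contradiction.

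For $m=h+2-\hgt F$ we have $j=E(i,h)$, so \eqref{short} gives $[F\,da_m]=0$. This contradiction shows that all $[F\,da_m]$ vanish.

The same argument with $\vartheta_{s,m}$, $m\ge0$, proves that $[F\,du_{s,m}]=0$. The terms with $da_k$ are now known to be killed. The first two coefficients in \eqref{recursion} become $2m+1$ and $2m$, and for $\hgt F<h$ the recursion holds for $m\ge h+1-\hgt F$.
\end{proof}

\begin{lemma}\label{lower}
Let $h\le d$ and $E(i,h)\le8\nu$. Then $V(i+\nu,h+1)$ implies $V(i,h)$.
\end{lemma}
\begin{proof}
Take a monomial form with $j\ge0$, pole order at most $i$ and height $h$. Write $F=a_0^{-\nu}\cdot a_0^\nu F$ and apply \eqref{compress}. Modulo $\fI^q$ we obtain monomial forms with $j\ge0$ and pole order at most $i+\nu$, whose coefficients have a large part of height at least $\hgt F-\nu$. Those of height greater than $h$ are killed by assumption. The others have a short coefficient and $j\le E(i+\nu,h)\le10\nu$. They are killed by \eqref{short}.
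\end{proof}

\subsection{Proof of Theorem~\ref{main}}

Put $h_0=\delta+\nu+1\le d$. For $h\le h_0$ let $i(h)$ be the largest integer with $E(i(h),h)\le8\nu$. Then $2i(h)\ge7\nu$. We prove $V(i(h),h)$ by descending induction on $h$.

The statement $V(0,h_0)$ holds for every current, and $E(1,h_0)=\nu+1$. So Lemma~\ref{raise} gives $V(i(h_0),h_0)$. Suppose that $V(i(h+1),h+1)$ holds. Lemma~\ref{lower} gives $V(i,h)$ for $i=i(h+1)-\nu$. Here $i\ge1$ and $E(i,h)\ge6\nu-2$, so repeated use of Lemma~\ref{raise} gives $V(i(h),h)$.

As $h\to-\infty$ we have $i(h)\to\infty$. Hence $\Lambda$ is admissible. We recover $P$ linearly from $\Lambda$ by evaluating on the forms $G\,da_0/a_0$. By Proposition~\ref{bound}, the space of relations has dimension at most $D_n(\delta)$.

It remains to show that the Faber--Zagier relations are independent in $S^d$. Let $P'$ be a non-trivial combination of their extensions from Lemma~\ref{FZ}. It is non-zero, and it kills $\mathfrak i^q$ because $qK''>\delta$. Choose a monomial $f_1^lF$ with $P'(f_1^lF)\ne0$ such that the large part of $F$ has maximal height. Then $\hgt F\le\delta$, and \eqref{compress} shows as above that $F$ is short. Hence $l=d-\hgt F-\#F\ge0$. So $P'$ is non-zero in $S^d$, and the theorem follows.\qed

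\section{Surfaces with boundary}\label{sec:boundary}

In this section we prove Proposition~\ref{P1}.

\subsection{Relations from a quartic potential}

The next lemma is a form of the $4$-spin relations of \cite{PPZ2}. We derive it from the Faber--Zagier relations by Janda's method of looking at the discriminant (\cite{Jan2}).

\begin{lemma}\label{quartic}
Let $\eta_1,\ldots,\eta_n\in\Q[a,t]I+\Q[a,t]\,tI_a$. In $H^*(\M_{g,n})$, the coefficients of $z^0$ and $z^2$ in $\Omega(I+z;\eta_1,\ldots,\eta_n)$ contain no negative powers of $a$.
\end{lemma}
\begin{proof}
A linear form on $H^{2d}(\M_{g,n})$, applied to $\Omega$, gives an element $G\in\K_{d,g-1}$ that is killed by the Faber--Zagier relations. Let $c$ be a non-degenerate critical point of a holomorphic function $W(x)$. Denote by $\langle\eta\rangle_c$ the stationary phase expansion at $c$ of
$$
(\pi t)^{-1/2}\int\eta(x)\,e^{-(W(x)-W(c))/t}dx.
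$$
These expansions are defined up to a common sign, which does not affect $G$. Consider
\begin{equation}\label{critical}
\sum_cG\big(\langle\eta_0\rangle_c;\langle\eta_1\rangle_c,\ldots,\langle\eta_n\rangle_c\big).
\end{equation}

Let first $W=x^3-3c^2x$ and $\eta_0(0)\ne0$. The Airy asymptotics (see \cite{BJP}) give
$$
\langle1\rangle_c=(3c)^{-1/2}A\big(t/1728c^3\big),\qquad \langle x\rangle_c=-c\,(3c)^{-1/2}B\big(t/1728c^3\big).
$$
By integration by parts, any $\langle\eta\rangle_c$ is a combination of these two. The coefficients are series in $t$ that depend holomorphically on $c^2$ and on any further parameters. Expand $G$ accordingly. The Taylor coefficient indexed by $\sigma$ and $e_1,\ldots,e_n$ comes with the factor $c^{\sum\sigma_i+\sum e_s-\delta-2}$. By \eqref{range}, the negative even powers of $c$ do not occur. The odd powers cancel in the sum over $\pm c$. So \eqref{critical} is holomorphic at $c=0$.

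Now let $W=x^4/4+c_2x^2+c_1x$ and $\eta_0=1+zx$. At a non-zero point of the discriminant two critical points collide, and near them a holomorphic change of coordinate brings $W$ to the above cubic form, up to a constant (\cite{CFU}). So each coefficient in $z$ of \eqref{critical} is a rational function of $(c_1,c_2)$ that is regular outside the origin. It is therefore a polynomial.

Specialize to $W=(x^2-a)^2/4$ and put $\widetilde I=\frac a2I+2tI_a$. The integral $\int e^{-W/t}dx$ satisfies \eqref{ODE}. From this we find
$$
\big(\langle1\rangle_c,\langle x\rangle_c,\langle x^2-\tfrac a2\rangle_c\big)=
\begin{cases}(I,\ \pm1,\ \widetilde I),&c=\pm\sqrt a,\\ \sqrt{-2}\,\big(I(a,-t),\ 0,\ -\widetilde I(a,-t)\big),&c=0.\end{cases}
$$
For each $s\ge1$ take $\eta_s=t^k$ or $t^k(x^2-\frac a2)$, with any $k\ge0$. By the homogeneity of $G$, the sum \eqref{critical} equals
$$
G(I+z;\ldots)+G(I-z;\ldots)\pm2^{1-g}G(I;\ldots),
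$$
where the remaining arguments are $t^kI$ or $t^k\widetilde I$. The lemma follows by multilinearity.
\end{proof}

\subsection{Gluing}

Let $\M^1_{g,n}$ be the circle bundle of tangent directions at an extra marked point, labelled $0$, over $\M_{g,n+1}$. It classifies surfaces with $n$ marked points and one boundary circle. Call an element of $\K_{d,g}$ \emph{realized} if it is the value of $f_0\,\Omega(\Psi;\Phi_1,\ldots,\Phi_n)$ on a class in $H_{2d}(\M^1_{g,n};\Q)$. If $G$ is realized, then every relation on $\M_{g,n}$ vanishes on $G/f_0$.

Under the boundary connected sum of surfaces the $\kappa$-classes are additive and the $\psi$-classes are preserved. So a product of realized elements, with disjoint sets of marked points, is realized. This product goes back to Miller \cite{Mil}, and it is used outside the stable range in \cite{GKR}. A point of $\M^1_{1,0}$ realizes $f_0$, and a point of $\M^1_{0,1}$ realizes $\gamma_{1,0}=\Phi_{1,0}/\Psi_0$. It remains to realize $f_k$, $\omega_k$ and $\gamma_{1,k}$ for $k\ge1$.

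\begin{lemma}\label{criterion}
Suppose that a homogeneous class $\cC\in H^{\rm even}(\oM_{g,n+1})$ vanishes on the boundary and that $\psi_0\cC=0$. Then $\Psi_0^{-1}\int\cC\,\Omega(\Psi;1,\Phi_1,\ldots,\Phi_n)$ is realized.
\end{lemma}
\begin{proof}
The kernel of the restriction to $\M_{g,n+1}$ consists of push-forwards from the normalized boundary (\cite[Corollaire 8.2.8]{Del}). So integration against $\cC$ descends to the image, which is $W_{2d}H^{2d}(\M_{g,n+1})$. The kernel of the pull-back to the circle bundle is $\psi_0H^{2d-2}$. By strictness of the weight filtration it meets $W_{2d}H^{2d}$ in $\psi_0W_{2d-2}H^{2d-2}$, where our linear form vanishes. Hence the form comes from a homology class of $\M^1_{g,n}$. On that space $\Psi_0^{-1}\Omega(\Psi;1,\Phi_1,\ldots)=f_0\,\Omega(\Psi;\Phi_1,\ldots)$.
\end{proof}

\subsection{Proof of Proposition~\ref{P1}}

We write $\res_a$ for the coefficient of $a^{-1}$. For functions of $a$ and $X$ it is, up to a constant, the residue at $y=0$ with $X$ fixed. We use three facts about the curve $X=y^4$.
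\begin{itemize}
\item If $H\in\K[[X]]((y))$ and $1/(X-y^4)$ is expanded in powers of $y$, then $\Res H\,dX/(X-y^4)=H|_{X=y^4}$.
\item On this curve $\partial a/\partial y=0$. So the first formula in \eqref{vformula} gives $\partial v/\partial y=\Psi_0$ and $\partial u_s/\partial y=\Phi_{s,0}$ there.
\item We have $\int_0^1(1-\tau^2)^{2j}d\tau=4^j\int_0^1(1-\tau^2)^j\tau^{2j}d\tau$. So if $c^4=-4$, then $c\,v(y,y^4)=v(cy,0)$ as functions of $(y,X)$, and similarly for $u_s$.
\end{itemize}
By the last fact, after rescaling, $v$ and $u_s$ on the curve are the series \eqref{vzero} in $\tilde a=(cy)^2$, and $X=-\tilde a^2/4$.

On $\oM_{g,1}$ consider the coefficients of $z^0$ and $z^2$ in $\lambda_g\lambda_{g-1}\res_a\Omega(I+z;I_a)$. They are killed by $\psi_0$, by Lemma~\ref{quartic}. By \eqref{socle}, their integrals against $\Omega(\Psi;1)$ are proportional to
$$
\Res\big(\res_aH\,y_{aX}\big)dX,\qquad H=v^{1-2g}\ \text{ and }\ H=w^2v^{-1-2g}.
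$$
Integrate by parts in $a$ and use \eqref{yder}. We obtain a multiple of $\res y\,(\partial H/\partial y)|_{X=y^4}\,dy$. So the two integrals are non-zero multiples of
$$
\Psi_0\res v^{-2g}d\tilde a\qquad\text{and}\qquad\Psi_0\res v^{-2g-2}\,a_0|_{X=-\tilde a^2/4}\;d\tilde a.
$$
By Lemma~\ref{criterion}, the first realizes $f_k$ when $g=2k+1$, and the second realizes $\omega_k$ when $g=2k$.

On $\oM_{g,2}$, with marked points $0$ and $1$, put
$$
\cC=\res_a\big(\mu_0\,\Omega(I;I_a,I_a)-\mu_1\,\Omega(I;I_{aa},I)\big).
$$
Then $\psi_0\cC=\lambda_g\lambda_{g-1}\res_aY$, where $Y=\Omega(I;tI_a,tI_a)-\Omega(I;t^2I_{aa},I)$. By \eqref{ODE} and Lemma~\ref{quartic}, the class $\res_aY$ is a push-forward from the boundary. The class $\lambda_g\lambda_{g-1}$ kills every boundary divisor except the section of the map $\pi$ that forgets the point $1$. So $\psi_0\cC$ is a push-forward from this section, and it vanishes if its image under $\pi_*$ does. We have
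$$
\Omega(I;\eta_0,\eta_1)=\pi^*\Omega(I;1)\,\eta_0(\psi_0)\,(\eta_1/I)(\psi_1).
$$
The definition of the $\kappa$-classes and the string equation now give
$$
\pi_*Y=-(tI_a)(\psi_0)\,\partial_a\Omega(I;1)-\Omega(I;tI_{aa})=-\partial_a\Omega(I;tI_a).
$$
This has no residue, so $\psi_0\cC=0$.

By \eqref{socle}, the integral of $\cC\,\Omega(\Psi;1,\Phi_1)$ is proportional to the double residue of
$$
v^{-2g}\big(y_{aX}\,(u_1)_a-y_{aa}\,(u_1)_X\big)\,da\wedge dX=v^{-2g}\,du_1\wedge dy_a.
$$
Up to a constant and an exact form, this is $y_av^{-2g-1}dv\wedge du_1$. Along $X=y^4$ we have $dv=(\Psi_0+4y^3\,\partial v/\partial X)\,dy$, with the partial derivative taken at fixed $y$, and similarly for $u_1$. By \eqref{yder}, the double residue is a non-zero multiple of
$$
\res v^{-2g-1}\big(\Psi_0\,du_1-\Phi_{1,0}\,dv\big)\big|_{X=y^4}.
$$
For $g=2k$ this is $\doteq\Psi_0\gamma_{1,k}$. So $\gamma_{1,k}$ is realized, and the proposition is proved.\qed

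\section{Technical lemmas}\label{sec:lemmas}

\begin{lemma}\label{flow}
For every $G\in\fI_K$, all coefficients of the image of $G$ in $\K[f_1^{-1}][[X]]$ lie in the ideal $\mathfrak i$ generated by $\fI_K|_{X=0}$.
\end{lemma}
\begin{proof}
We may ignore the variables $u_{s,m}$. By homogeneity, every term of $\xi a_m$ has height at least $m-1$, and there are finitely many terms of each height. Together with Lemma~\ref{derivative}, this shows that $\xi$ acts on $\B[a_2^{-1}]/\fI_K$, and that $\vartheta_e(\xi)=0$ in this ring for all $e\ge1$.

The equation $\vartheta_1(\xi)=0$ gives $\theta\equiv-a_1^2/(6a_2)$ modulo $a_0$. So the formula
$$
G\longmapsto\sum_j\frac{X^j}{j!}\,(\theta^{-1}\xi)^jG\,\Big|_{a_0=0,\ a_{k+1}=f_k}
$$
defines a homomorphism from $\B[a_2^{-1}]/\fI_K$ to $(\K[f_1^{-1}]/\mathfrak i)[[X]]$. It gives a solution of the system $\vartheta_0=dX$, $\vartheta_e=0$, with initial values $a_0=0$, $a_{k+1}=f_k$. Such a solution is unique, because at $a_0=0$ the system is triangular in the $\dot a_e$, with invertible diagonal entries $\frac{2e-1}{4e-1}a_1$. So it is the reduction modulo $\mathfrak i$ of our series $a_m(X)$.
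\end{proof}

In the next lemma $\Bbbk$ is a complete algebraically closed non-archimedean field with value group $\mathbb R_{>0}$ and residue characteristic $0$.

\begin{lemma}\label{monodromy}
Let $a(v)=\sum a_mv^{4m-2}$ be a series over $\Bbbk$ that converges for $0<|v|<R$, with $a_2=1$ and $(a_0,a_1)\ne(0,0)$. Suppose that the term $v^6$ strictly dominates on a circle $|v|=\varrho<R$, and that $r_k=0$ for all $k\ge1$. Then $v^6$ strictly dominates for all $\varrho\le|v|<R$.
\end{lemma}
\begin{proof}
Otherwise a term $a_mv^p$ with $p>6$ strictly dominates on some circle $|v|=R'$, where $\varrho<R'<R$. Put $h_0=\varrho^6$ and $h_1=|a_m|R'^p$. By Weierstrass preparation, the equation $a(v)=h$ for $|v|\le R'$ is a monic polynomial equation in $v$ over the disc $|h|\le h_1$. Its set of roots is stable under $v\mapsto-v$.

Let $\mathcal F_0$ and $\mathcal F_1$ be the fields of meromorphic functions on $|h|\le h_0$ and on $h_0\le|h|\le h_1$. We take the roots in an algebraic closure of the field of meromorphic functions on $|h|=h_0$. This field contains $\mathcal F_0$ and $\mathcal F_1$. Six roots come from the circle $|v|=\varrho$. They are the branches of a series $\sum_{j\in\Z}c_jh^{(4j+1)/6}$, with $r_k=(12k-3)c_{3k-1}$. If $a_0\ne0$, there are two further roots near $v=0$, which we call \emph{polar}. We call these six or eight roots \emph{inner}.

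Over $|h|\le h_0$, the part of the preimage in $|v|\le\varrho$ is a disc or an annulus, and it is a connected component. So the inner roots form one Galois orbit over $\mathcal F_0$. Over $h_0\le|h|\le h_1$, the part of the preimage in $|v|\ge\varrho$ is a closed disc with finitely many open discs removed. It is connected, so the $p$ non-polar roots form one Galois orbit over $\mathcal F_1$.

Let $T$ be the three branches that correspond to one choice of $h^{1/2}$. Since $r_k=0$ for $k\ge1$, their sum is
$$
\Sigma=3\sum_{k\le0}c_{3k-1}h^{2k-1/2}.
$$
This converges for all $|h|\ge h_0$, so $\Sigma^2\in\mathcal F_1$.

Extend the Gauss norm of radius $h_1$ from $\mathcal F_1$ to its algebraic closure. The non-polar roots have norm $R'$, while $\Sigma$ and the polar roots have smaller norm. Divide all roots by a fixed element of $T$ and pass to the residue field. The non-polar roots reduce bijectively to the $p$-th roots of unity, and the polar ones reduce to $0$. Three roots of unity with zero sum form a coset of the cube roots of unity. Hence $T$ reduces to the cube roots of unity, and the six branches reduce to the sixth roots of unity.

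Conjugating over $\mathcal F_1$, and changing the sign if necessary, we find a triple $T'$ with sum $\Sigma$ that contains a non-inner root. It also reduces to a coset of the cube roots of unity. So none of its elements is inner.

Next, there is an automorphism $\varphi$ over $\mathcal F_0$ with $\varphi T\ne\pm T$. If $a_0\ne0$, send an element of $T$ to a polar root. If $a_0=0$ and there were no such $\varphi$, then $\Sigma^2$ would lie in $\mathcal F_0$. Being integral, it would be holomorphic on $|h|\le h_0$. It contains only negative powers of $h$, so it would vanish. This is impossible, as $|r_0|=|a_1|\ne0$ when $a_0=0$.

The triple $\varphi T$ consists of inner roots, contains no two opposite roots, and differs from $\pm T$. So its reductions add up to a non-zero element $\beta$ of $\Z[e^{2\pi i/3}]$. The triple $\varphi T'$ has the same sum. Thus $\beta$ is a sum of three roots of unity whose orders do not divide $6$. The normalized trace of such a root of unity to $\Q(e^{2\pi i/3})$ has complex absolute value at most $\frac14$. Hence $1\le|\beta|\le\frac34$, a contradiction.
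\end{proof}

\section{Proofs of Propositions~\ref{P2} and~\ref{P3}}\label{sec:proofs}

\subsection{Proof of Proposition~\ref{P2}}

Over $Q$ we have $a=v^2p(v^4)$ with a polynomial $p(z)=1+f_1z+\cdots$ of degree less than $K$. The series $a'\cdot a_0|_{X=-a^2/4}$ is also a polynomial in $v$. Let $Q_0\subset Q$ be the ring generated by $\frac12$ and the coefficients of these two polynomials. Dividing by $a'$, inverting the series $X=-zp(z)^2/4$ and taking a square root, we see that $w=\sum w_jX^{j+1/2}$ has all its coefficients in $Q_0$. By \eqref{vzero} and Lagrange inversion,
$$
[z^j]\,p^{-2j-1/2}=(-1)^j\frac{(2j-1)!!\,(2j+1)!!}{(4j-1)!!}\,w_j.
$$

Let $\ell$ be a large prime, and let $j=\frac{\ell-1}2+k+i\ell$ with $1\le k\le\ell/4$ and $0\le i\le K$. The numerator on the right has $\ell$-adic valuation $2i+2$, and the denominator has valuation $2i+1$. So the left side vanishes in $Q_0/\ell Q_0$. Put $e=\frac{\ell+1}2-2k$. Then $p^{-2j-1/2}=p^e(p^\ell)^{-2i-3/2}$, and modulo $\ell$ the second factor is a series in $z^\ell$ with constant term $1$. By induction on $i$,
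\begin{equation}\label{congruence}
[z^{(\ell-1)/2+k+i\ell}]\,p^e\equiv0\pmod\ell\qquad(0\le i\le K).
\end{equation}

Suppose that at some maximal ideal of $Q$ the polynomial $p$ has degree $m\ge2$. The residue field is a number field. Write $\frac{m+1}{4m+2}=\frac xy$ in lowest terms, so that $y\ge2m+1\ge5$. By Dirichlet's theorem there are infinitely many primes $\ell\equiv-x\pmod y$. For large such $\ell$, the integer $k=(\ell+x)/y$ is at most $\ell/4$ and satisfies
$$
me\equiv\frac{\ell-1}2+k\pmod\ell.
$$
So \eqref{congruence} applies to the leading coefficient $f_m^e$ of $p^e$. The non-zero algebraic number $f_m$ then has positive valuation at infinitely many primes, which is absurd. By the Nullstellensatz, $f_2,f_3,\ldots$ are nilpotent in $Q$.

Now fix $k$ and take $i=0$. The index in \eqref{congruence} is $e+3k-1$. In $Q_0[f_1^{-1}]$ we get
$$
[z^{3k-1}]\big(1+f_1^{-1}(z^{-1}+f_2z+f_3z^2+\cdots)\big)^e\equiv0\pmod\ell.
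$$
Since $f_2,f_3,\ldots$ are nilpotent, only a bounded number of terms of the binomial expansion contribute. So the left side is a polynomial in $e$ that does not depend on $\ell$. Its value at $\frac12-2k$ is $r_k|_{X=0}$, up to a power of $f_1^{1/2}$. As $e\equiv\frac12-2k$, this value is divisible by every large prime. By generic freeness, $Q_0[f_1^{-1}]$ becomes a free module over a localization of $\Z$ after one integer is inverted. Hence the value is zero.\qed

\subsection{Proof of Proposition~\ref{P3}}

Put $a_2=1$ and let $\mathcal O$ be the ring of all formal series in $a_0,a_1,a_3,a_4,\ldots$ over $\Q$. Let $\mathfrak r=(r_1,r_2,\ldots)\subset\mathcal O$. In this proof $\fb_h\subset\mathcal O$ consists of the series in which the large part of every monomial has height at least $h$. It suffices to prove the proposition in $\mathcal O$, with $\mathfrak r$ in place of $\fI_K$. Indeed, the $r_k$ are homogeneous when $a_m$ has weight $m-2$. We can take homogeneous components, discard the monomials of height at least $K$, and restore the powers of $a_2$.

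\emph{Step 1.} For $i\le1$ and $3\le j\le M$, the product $a_ia_j$ is nilpotent in the complete Noetherian local ring $\mathcal O/(\mathfrak r+\fb_1)$. Otherwise there is a local homomorphism from this ring to $\mathbb C[[x]]$ that does not kill $a_ia_j$. It gives a Laurent polynomial $a(v)$ of degree greater than $6$, in which $v^6$ dominates on $|v|=1$. This contradicts Lemma~\ref{monodromy}.

\emph{Step 2.} We claim that $G=a_ia_j^M\,T^{(M-1)(j-2)}$ is integral over the subring $\mathcal R=\bigoplus_{h\in\Z}\fb_hT^h$ of $(\mathcal O/\mathfrak r)[T^{\pm1}]$. If it is not, there is a valuation with $\val(\mathcal R)\ge0$ and $\val(G)<0$. Then $\tau=\val(T^{-1})$ is positive. The formula
$$
|H|=2^{-\sup\{x\in\Q\,:\,\val(H)\ge x\tau\}}
$$
defines a multiplicative non-archimedean seminorm on $\mathcal O/\mathfrak r$. It is bounded by $1$, and it satisfies
$$
|\fb_h|\le2^{-h},\qquad|a_i|>0,\qquad|a_j|>2^{-(j-2)}.
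$$
Put $\rho_-=\max(|a_0|^{1/2},|a_1|)$ and $\rho_+=\max_{m\ge3}|a_m|^{1/(m-2)}$. Then $\rho_->0$ and $\rho_+>\frac12$. By Step~1 we have $\rho_-\rho_+<1$.

A monomial of height $h$ in $r_k$ contains $a_0^xa_1^y$ with $2x+y=h-3k+1$. So the terms of $r_k$ of height at least $h$ can be grouped into finitely many products of a monomial in $a_0,a_1$, a monomial in the small variables and an element of some $\fb_{h'}$, each of seminorm at most $\rho_-^{h-3k+1}\rho_+^h$. This bound tends to $0$. Hence, in a complete field that contains the quotient by the kernel of the seminorm, the series $r_k$ converges to $0$.

Over this field $a(v)$ converges for $0<|v|^4<2$. The term $v^6$ dominates for $\rho_-<|v|^4<1/\rho_+$, but not for $1/\rho_+<|v|^4<2$. After enlarging the field, this contradicts Lemma~\ref{monodromy}. The claim is proved.

\emph{Step 3.} By Step~2, $\mathcal R[G]$ is a finite $\mathcal R$-module. So all powers of $G$ lie in $T^C\mathcal R$ for some $C$. This means that
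$$
a_i^Na_j^{MN}\in\fb_{(M-1)(j-2)N-C}+\mathfrak r\qquad\text{for all }N.
$$
There are finitely many pairs $(i,j)$, so every sufficiently large $N$ has the required property.\qed

\end{document}
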